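\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\wh}{\widehat}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Ld}[1]{{}^L\!{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\lb}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\1}{\mathbf 1}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\cusp}{\mathrm{cusp}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
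\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\title[Root Numbers in Families and the Witten Anomaly]{Root Numbers in Families of Automorphic Representations and the Witten Anomaly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group with discrete series at infinity and let $r$ be a symplectic representation of its $L$-group. We determine the distribution of the root numbers $\eps(\pi,r)$ in the Shin--Templier families of principal level $\mf n$, uniformly in the weight and up to an error $O(\sum_{v|\mf n}q_v^{-1})$. The answer depends on a parity invariant of $r$, its Witten anomaly. If the anomaly is nonzero, the signs equidistribute. If it is zero, almost every member of the family has one explicit sign, once its components at a fixed set of bad places are specified.

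The second case always holds unless $G$ has a factor of type $B_n$. For example, almost all Siegel cusp forms of genus $5$, even weight $k\geq 10$, trivial central character and large prime principal level have spinor root number $-1$. The main step is a closed formula for local root numbers, valid for every $G$ and $r$, on a set of representations of nearly full Plancherel measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
A main reason to prove Sato--Tate equidistribution for a family of automorphic representations is to find the symmetry type of its $L$-functions in the sense of Katz and Sarnak \cite{KS99}. For the $L$-functions $L(s,\pi,r)$ of a family on a general group $G$, Shin and Templier \cite{ST16} showed, assuming functoriality, that the one-level density is governed by the Frobenius--Schur indicator of $r$. This identifies the type unless $r$ is symplectic. In that case there are three candidates, $\SO(\mathrm{even})$, $\SO(\mathrm{odd})$ and their equal mixture $\mathrm O$, and one-level densities of small support cannot separate them.

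The missing information is the distribution of the root numbers $\eps(\pi,r)=\pm1$. Sarnak, Shin and Templier \cite[\S1]{SST16} list it as the last invariant needed to state their universality conjecture, and they point out that the Sato--Tate measure does not determine it. This paper computes it for the families of \cite{ST16} and \cite{Dal22}, for all $G$ and all symplectic $r$.

Modular forms suggest that the two signs should occur equally often. In the principal level aspect this turns out to be exceptional. It happens exactly when $r$ has odd Dynkin index on some root subgroup $\SL_2\to\wh G$. That condition is familiar elsewhere. It is the nonvanishing of $\pi_4(\wh G)\to\pi_4(\Sp(V))=\Z/2$, which is Witten's anomaly \cite{Wit82}. It appears in this form in the theory of Coulomb branches \cite{BDFRT22}, and a refinement of it appears in relative Langlands duality \cite[\S5.1]{BZSV24}. The invariant, including its description by a sum of weights modulo $2$, is taken from these works. What is new here is its role in the statistics of families.

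Earlier work on signs in harmonic families treats particular $r$. The closest result is by Dalal and Gerbelli-Gauthier \cite{DGG24}. They use the twisted trace formula to prove weight-aspect equidistribution of the standard root numbers of self-dual representations of $\GL_{2n}$ with suitable fixed conductor. They also give evidence that equidistribution can fail for conjugate self-dual representations. Ricotta and Royer \cite{RR07} study the signs of odd symmetric powers at level $\Gamma_0(p)$, where the local component is a twist of the Steinberg representation. Kim, Wakatsuki and Yamauchi \cite{KWY18} meet the problem of separating the three orthogonal types for spinor $L$-functions of genus $2$.

Our local computation rests on a theorem of Fr\"ohlich and Queyrut \cite{FQ73}. The same theorem is the standard tool for the root numbers of depth zero parameters in the Gross--Prasad conjectures; see \cite{GR06} and \cite{GGP12}. Those computations concern tensor products of standard representations, and they are the model for proposition \ref{localformula}.

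\subsection{Summary}
\subsubsection{The families}\label{families}
Let $F$ be a totally real field. Let $G$ be a connected reductive group over $F$ such that $G_\infty=G(F\otimes\R)$ has a compact maximal torus. Write $\Ld G=\wh G\rtimes\Gal(E/F)$ for a large enough finite Galois extension $E$, and fix
\[
r:\Ld G\to\Sp(V).
\]
Fix a finite set $S_0$ of finite places outside of which $E$ is unramified and $G$ has a reductive model. For a split group one can take $S_0=\emptyset$. Fix a compact open subgroup $U_0\subset G_{S_0}$. For an ideal $\mf n$ prime to $S_0$, let $U(\mf n)$ be the product of $U_0$ and the principal congruence subgroup of level $\mf n$ away from $S_0$.

Let $\xi$ be a regular dominant weight and $\Pi(\xi)$ the corresponding discrete series $L$-packet. The family $\mc F=\mc F(\xi,\mf n)$ consists of the discrete automorphic representations with $\pi_\infty\in\Pi(\xi)$, counted with the weights
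\[
a(\pi)=m_\disc(\pi)\dim(\pi^\infty)^{U(\mf n)}.
\]
Put $|\mc F|=\sum_\pi a(\pi)$ and
\[
\delta(\mf n)=\sum_{v|\mf n}q_v^{-1}.
\]

The root number of $\pi$ is $\eps(\pi,r)=\prod_v\eps(r\circ\varphi_{\pi_v})$, where $\varphi_{\pi_v}$ is the Langlands parameter of $\pi_v$. We write $\eps^{S_0}(\pi,r)$ for the product over $v\notin S_0$. We need the parameters only of unramified representations, of real discrete series, and of representations attached to regular characters of unramified tori. For these there are standard explicit recipes, recalled in section \ref{parameters}. The results hold however parameters are assigned to the remaining representations.

\subsubsection{The result}
Let $\Xi$ be the set of nonzero weights of $\wh G$ on $V$, let $d_\lb$ be the multiplicity of $\lb$, and let $\Xi^+$ be a set of representatives for $\Xi/\pm1$. The Dynkin index of $r$ at a root $\alpha$ of $\wh G$ is
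\[
I_\alpha=\sum_{\lb\in\Xi^+}d_\lb\langle\lb,\alpha^\vee\rangle^2.
\]
Call $r$ \emph{anomalous} if some $I_\alpha$ is odd, and \emph{anomaly-free} otherwise.

An anomaly-free $r$ determines an element $z_r\in Z_G(F)$ with $z_r^2=1$ and a character $\eta_r:\Gal(E/F)\to\{\pm1\}$; see section \ref{anomaly}. Both are trivial if $G$ is split and adjoint. We then normalize local root numbers by
\[
\eps^\natural(\pi_v,r)=\eps(r\circ\varphi_{\pi_v})\,\om_{\pi_v}(z_r).
\]
The product of these over the real places depends only on $\xi$. We call it $\eps^\natural_\infty(\xi)$ and compute it in proposition \ref{archformula}.

Finally, for a compactly supported bi-$U_0$-invariant function $f_0$ on $G_{S_0}$, put $\bar f_0(\pi)=\tr\pi_{S_0}(f_0)/\dim\pi_{S_0}^{U_0}$.

\begin{thm}\label{main}
Let $\xi$ be regular and let $\mf n\neq(1)$ be prime to $S_0$.
\begin{enumerate}
\item
If $r$ is anomalous, then for every $f_0$,
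\[
\sum_{\pi\in\mc F}a(\pi)\,\eps^{S_0}(\pi,r)\,\bar f_0(\pi)=O\big(\delta(\mf n)|\mc F|\big).
\]
\item
If $r$ is anomaly-free, then
\begin{equation}\label{sign}
\eps(\pi,r)=\eta_r(\mf n)\,\eps^\natural_\infty(\xi)\prod_{v\in S_0}\eps^\natural(\pi_v,r)
\end{equation}
for all $\pi\in\mc F$ outside a set of total weight $O(\delta(\mf n)|\mc F|)$.
\end{enumerate}
The implied constants are independent of $\xi$ and $\mf n$. Case (1) can occur only if $G_{\overline F}$ has a simple factor of type $B_n$ for some $n\geq1$.
\end{thm}

Suppose $S_0=\emptyset$ and $\delta(\mf n)\to0$. Then the proportion of odd root numbers tends to $1/2$ in the first case. In the second case it approaches $0$ or $1$, according to \eqref{sign}. Some examples over $\Q$, justified in section \ref{corollaries}:
\begin{center}
\begin{tabular}{lll}
$G$ & $r$ & limiting signs\\ \hline
$\SO_{2n+1}$ & standard & equidistributed\\
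$\PGL_2$ & $\Sym^a$, $a\equiv1\pmod 4$ & equidistributed\\
$\PGL_2$ & $\Sym^a$, $a\equiv3\pmod 8$ & $-1$\\
$\PGL_2$ & $\Sym^a$, $a\equiv7\pmod 8$ & $+1$\\
$\PGSp_4$ & spin & equidistributed\\
$\PGSp_{2n}$, $n\equiv1,2\pmod4$, $n\geq5$ & spin & constant, depending on $\xi$\\
split adjoint $E_7$ & dimension $56$ & constant, depending on $\xi$
\end{tabular}
\end{center}
Section \ref{single} gives versions in which $\pi_\infty$ is a single discrete series, as in \cite{Dal22}.

The argument has four steps:
\begin{enumerate}
\item
Attach to $r$ a sign character $\sgn_r$ of the Weyl group and an element $z_T$ of order at most $2$ in every maximal torus $T$. The anomaly vanishes exactly when $z_T$ is central, and also exactly when $\sgn_r$ is trivial on the Weyl group.
\item
Show that a parameter coming from a regular character $\theta$ of level $n$ of an unramified torus $T$ of type $w$ has root number $\sgn_r(w)^n\theta(z_T)$.
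\item
Observe that the pair $(T,\theta)$ can usually be read off from a representation of the finite group $G(\mc O_v/\mf p_v^n)$, and average over these representations.
\item
Use Arthur's trace formula to show that these representations occur in $\mc F$ with their Plancherel frequencies.
\end{enumerate}
Step (3) replaces the Atkin--Lehner operators and integral representations of earlier work. This is why $r$ can be arbitrary.

\subsubsection{What is not proved}
The theorem identifies the symmetry type predicted by \cite{SST16}, but it proves no new density theorem for zeros. Along the powers of one fixed prime $v$, it determines the proportions of the signs only up to $O(q_v^{-1})$. We do not compute exact limits there, since that would involve ramified tori. The results concern principal level and do not transfer to families such as $\Gamma_0(p)$, which have a different local measure.

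\subsection{Notational Conventions}
\begin{itemize}
\item
At a finite place $v$, the ring of integers is $\mc O_v$, its maximal ideal is $\mf p_v$, and the residue field $k_v$ has $q_v$ elements.
\item
$W_L$ and $I_L$ are the Weil and inertia groups of a local field $L$. Characters of $W_L$ and of $L^\times$ are identified.
\item
For $v\notin S_0$, $K_v=G(\mc O_v)$ has volume $1$, and $K^{S_0}=\prod_{v\notin S_0}K_v$.
\item
$\wh T$ is the maximal torus in a Galois-stable pinning of $\wh G$, and $X=X^*(\wh T)$. For a maximal torus $T$ of $G$ we identify $X_*(T)$ with $X$ in the usual way, up to the Weyl group.
\item
$\Om$ is the Weyl group and $\tOm=\Om\rtimes\Gal(E/F)$. The Galois action on any $X_*(T)$ is through $\tOm$.
\item
$\rho$ is half the sum of the positive roots of $G$. We write $\dim\xi$ for the dimension of the representation with highest weight $\xi$, and $m(\xi)$ for the smallest pairing of $\xi+\rho$ with a positive coroot.
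\item
$\om_\pi$ is the central character of $\pi$, and $\pi[\tau]$ is its $\tau$-isotypic subspace.
\item
$q_0$ is a constant that we enlarge finitely many times. It and all implied constants depend only on $F$, $G$ with its model, $r$, $U_0$ and $f_0$.
\end{itemize}

\section{Background}

\subsection{The Simple Trace Formula}\label{stf}
For $h\in C_c^\infty(G(\A^\infty))$ and a discrete series $\pi_0$, put
\[
\Tr_{\pi_0}(h)=\sum_{\pi:\,\pi_\infty=\pi_0}m_\disc(\pi)\tr\pi^\infty(h),\qquad
\Tr_\xi(h)=\sum_{\pi_0\in\Pi(\xi)}\Tr_{\pi_0}(h).
\]
For regular $\xi$, Arthur's formula \cite[\S6]{Art89} has the shape
\begin{equation}\label{arthur}
\Tr_\xi(h)=\sum_M\sum_\gamma b_M(\gamma)\,\Phi_M(\gamma,\xi)\,O^M_\gamma(h_M);
\end{equation}
see also \cite[\S2.2]{Dal22}. Here $M$ runs over finitely many Levi subgroups and $\gamma$ over the semisimple classes of $M(F)$ that are elliptic at infinity. The function $h_M$ is the constant term of $h$, $O^M_\gamma$ is the orbital integral, and $b_M(\gamma)$ is independent of $\xi$ and $h$. We use three properties.
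\begin{itemize}
\item
If $h$ is supported in a given compact set, only a fixed finite set of pairs $(M,\gamma)$ contributes.
\item
For each pair, $|\Phi_M(\gamma,\xi)|\ll\dim\xi$ uniformly in $\xi$. For $M=G$ this is the trivial bound for a character, and for $M\neq G$ see \cite[lem.~6.11]{ST16}.
\item
If $M=G$ and $\gamma$ is central, the term is $b\,(\dim\xi)\,u_\xi(\gamma)h(\gamma)$. Here $b>0$ is a constant, $|u_\xi(\gamma)|=1$, and $u_\xi(1)=1$.
\end{itemize}

The main term in Dalal's theorem \cite[thm.~9.1.1]{Dal22} is the same for all members of a packet. So for fixed $h$, regular $\xi$ and $\pi_0\in\Pi(\xi)$, that theorem gives
\begin{equation}\label{dalal}
\Tr_{\pi_0}(h)=|\Pi(\xi)|^{-1}\Tr_\xi(h)+O_h\big(m(\xi)^{-1}\dim\xi\big).
\end{equation}
This rests on the stable trace formula. We use it only in corollary \ref{weightaspect}.

\subsection{Local Root Numbers}\label{epsfacts}
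All $\eps$-factors are evaluated at the center, with self-dual measures. The root number of a symplectic representation is $\pm1$ and does not depend on the additive character.

At a finite place $v$, choose an additive character $\psi$ that is trivial on $\mc O_v$ but not on $\mf p_v^{-1}$. On an unramified extension $L$ we use $\psi\circ\tr_{L/F_v}$, which has the same property. The first three facts below are in \cite[\S3]{Tat79}.
\begin{enumerate}
\item[(E1)]
$\eps$ is multiplicative in exact sequences and equals $1$ on unramified representations. It is therefore invariant under induction from unramified extensions.
\item[(E2)]
$\eps(U\oplus U^\vee)=(\det U)(-1)$.
\item[(E3)]
If $\chi$ is a character of $L^\times$ with conductor exponent $n$, $U$ is unramified, and $\varpi$ is a uniformizer, then $\eps(\chi\otimes U)=\eps(\chi)^{\dim U}(\det U)(\varpi)^n$.
\item[(E4)]
(Fr\"ohlich--Queyrut \cite[thm.~3]{FQ73}.) If $L/L_0$ is quadratic and $\chi$ is a character of $L^\times/L_0^\times$, then $\eps(\chi)=\chi(y)$ for any $y\in L^\times$ with $\tr_{L/L_0}y=0$.
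\end{enumerate}
At a real place, with the standard additive character and $a\in\frac12\Z$,
\begin{equation}\label{realeps}
\eps\big(\Ind_{\C^\times}^{W_\R}(z/\bar z)^a\big)=i^{2|a|+1}.
\end{equation}

\section{The Anomaly}\label{anomaly}

\subsection{Two Invariants}
The multiplicities $d_\lb$ are invariant under $\tOm$ and under $-1$. Hence the class
\[
\zeta=\sum_{\lb\in\Xi^+}d_\lb\lb\ \in X/2X
\]
is independent of $\Xi^+$ and fixed by $\tOm$. For every maximal torus $T$ of $G$, over a field of characteristic not $2$, it defines a rational point
\[
z_T=\zeta(-1)\in T,\qquad z_T^2=1.
\]
In the same way, $\tOm$ preserves the polynomial $\prod_{\lb\in\Xi^+}\lb^{d_\lb}$ up to sign. This defines a character
\[
\sgn_r:\tOm\to\{\pm1\},\qquad \sgn_r(w)=\prod_{\lb\in\Xi^+,\ w\lb\notin\Xi^+}(-1)^{d_\lb},
\]
which is also independent of $\Xi^+$.

\begin{lem}\label{parity}
For every root $\alpha$ of $\wh G$,
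\[
(-1)^{I_\alpha}=(-1)^{\langle\zeta,\alpha^\vee\rangle}=\sgn_r(s_\alpha).
\]
If this sign is $-1$, then $\alpha\in2X$.
\end{lem}

\begin{proof}
The first equality holds because $j^2\equiv j\pmod 2$.

For the second, let $s_\alpha$ act on $\Xi/\pm1$. On an orbit of size two, choose the representatives $\lb$ and $s_\alpha\lb$. The orbit then contributes an even number to $I_\alpha$ and $+1$ to $\sgn_r(s_\alpha)$. A class with $s_\alpha\lb=\lb$ contributes $0$ and $+1$. The remaining classes are represented by $\lb=j\alpha/2$ with $j\geq1$, and they contribute $j^2d_\lb$ and $(-1)^{d_\lb}$.

It therefore suffices to show that $d_\lb$ is even when $j$ is even. The subspace $\bigoplus_{l\in\Z}V_{l\alpha}$ is nondegenerate and stable under the $\SL_2$ attached to $\alpha$. Its irreducible constituents have odd dimension, so they are orthogonal. An orthogonal irreducible representation has even multiplicity in a symplectic one. Hence every $d_{l\alpha}$ is even.

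Finally, $s_\alpha\zeta=\zeta$ says that $\langle\zeta,\alpha^\vee\rangle\alpha\in2X$.
\end{proof}

\subsection{Consequences}
The coroots of $\wh G$ are the roots of $G$, so the lemma can be restated as follows.

\begin{cor}\label{dichotomy}
\begin{enumerate}
\item
If $r$ is anomaly-free, then $z_T$ is a central element $z_r\in Z_G(F)$ that is independent of $T$, and $\sgn_r$ factors through a character $\eta_r$ of $\Gal(E/F)$.
\item
If $r$ is anomalous, then some root of $G$ takes the value $-1$ on $z_T$, and $G_{\overline F}$ has a simple factor of type $B_n$ with $n\geq1$.
\end{enumerate}
\end{cor}

\begin{proof}
Only the last claim needs comment. A root in $2X$ pairs evenly with every coroot. Among irreducible root systems, this happens only for the long roots of type $C_n$, $n\geq1$. The dual type is $B_n$.
\end{proof}

We evaluate $\eta_r$ on ideals prime to $S_0$ through Frobenius elements.

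\section{Lemmas on Local Root Numbers}

\subsection{Archimedean Places}
Let $v$ be real and put $\mu=\xi_v+\rho$. Choose $\Xi^+$ so that $\langle\lb,\mu\rangle\geq0$ for all $\lb\in\Xi^+$, and let $\zeta^+=\sum_{\lb\in\Xi^+}d_\lb\lb\in X$ be the corresponding lift of $\zeta$.

\begin{prop}\label{archformula}
Let $\varphi$ be the discrete series parameter of weight $\xi_v$, and let $V_0$ be the zero weight space. Then
\[
\eps(r\circ\varphi)=c_v\cdot i^{\langle\zeta^+,2\rho\rangle}\cdot(-1)^{\langle\zeta,\xi_v\rangle},
\qquad c_v=\eps(V_0)\,i^{(\dim V-\dim V_0)/2},
\]
and $c_v$ is independent of $\xi_v$. If $r$ is anomaly-free, the normalized root number is $c_v\,i^{\langle\zeta^+,2\rho\rangle}$. In particular, it is constant as $\mu$ varies in a chamber cut out by the hyperplanes $\lb^\perp$, $\lb\in\Xi$.
\end{prop}

\begin{proof}
On $\C^\times$ the parameter is $z\mapsto(z/\bar z)^\mu$. The other component of $W_\R$ maps to a fixed coset of $\wh T$, which acts on $\wh T$ by inversion. So the representation $V_0$ does not depend on $\xi_v$, and $V_\lb\oplus V_{-\lb}$ is a sum of $d_\lb$ copies of $\Ind(z/\bar z)^{\langle\lb,\mu\rangle}$. By \eqref{realeps},
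\[
\eps(r\circ\varphi)=\eps(V_0)\prod_{\lb\in\Xi^+}i^{d_\lb(2\langle\lb,\mu\rangle+1)}=c_v\,i^{2\langle\zeta^+,\xi_v+\rho\rangle}.
\]
In the anomaly-free case, $(-1)^{\langle\zeta,\xi_v\rangle}=\xi_v(z_r)$ is the value at $z_r$ of the central character of the packet.
\end{proof}

\subsection{Non-Archimedean Places}\label{nonarch}
Fix a finite $\tOm$-stable set $\Sigma\subset X\setminus\{0\}$ that contains
\begin{itemize}
\item
$\Xi$ and the roots of $\wh G$,
\item
a nonzero element of $(u-1)X$ for each $u\in\Om\setminus\{1\}$.
\end{itemize}

Let $v\notin S_0$ have odd residue characteristic, and let $T$ be a maximal torus of $G$ over $\mc O_v$. The Frobenius $\sigma$ acts on $X=X_*(T)$ by an element $w_T\in\tOm$ lying over the Frobenius in $\Gal(E/F)$. Let $\theta$ be a character of $T(\mc O_v)$. If $\lb\in X$ is defined over the unramified extension $L$ of degree $f$, put
\begin{equation}\label{thetalambda}
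\theta_\lb(x)=\theta\big(N_{L/F_v}\lb(x)\big)=\theta\Big(\prod_{j=0}^{f-1}(w_T^j\lb)(\sigma^jx)\Big),\qquad x\in\mc O_L^\times.
\end{equation}
The Langlands correspondence for tori attaches to $\theta$ a homomorphism $\hat\theta:I_{F_v}\to\wh T$. It is characterized by $\lb\circ\hat\theta=\theta_\lb$ for all $\lb$. If $s\in W_{F_v}$ lifts $\sigma$, then $\hat\theta(sxs^{-1})=w_T\hat\theta(x)$.

\begin{dfn}
Let $n\geq1$. The character $\theta$ is \emph{regular of level $n$} if $\theta_\lb$ has conductor exponent exactly $n$ for every $\lb\in\Sigma$.
\end{dfn}

\begin{prop}\label{localformula}
Let $\theta$ be regular of level $n$. Let $\varphi:W_{F_v}\times\SL_2\to\Ld G$ be any Langlands parameter whose restriction to $I_{F_v}$ is $\hat\theta$. Then
\[
\eps(r\circ\varphi)=\sgn_r(w_T)^n\,\theta(z_T).
\]
\end{prop}

\begin{proof}
Write $w=w_T$.

\underline{The shape of $\varphi$:} No root is trivial on the image of $\hat\theta$. No $u\in\Om\setminus\{1\}$ fixes $\hat\theta$, since otherwise $\theta_\lb$ would be trivial for all $\lb\in(u-1)X$. The centralizer of $\hat\theta$ in $\wh G$ is therefore $\wh T$. It follows that $\varphi$ is trivial on $\SL_2$ and that $\varphi(s)$ normalizes $\wh T$. The image of $\varphi(s)$ in $\tOm$ has the same effect on $\hat\theta$ as $w$ and differs from $w$ by an element of $\Om$. So it equals $w$, and $\varphi(s)V_\lb=V_{w\lb}$.

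Thus $V$ is the orthogonal sum of the subrepresentations $V_0$ and $V_O=\bigoplus_{\lb\in O}V_\lb$, where $O$ runs over the orbits of $\langle w,-1\rangle$ on $\Xi$. The representation $V_0$ is unramified and has root number $1$. Both $\sgn_r(w)$ and $z_T$ are products over the orbits $O$, of factors that we call $\sgn_O(w)$ and $z_O$. We prove that
\[
\eps(V_O)=\sgn_O(w)^n\theta(z_O).
\]
Pick $\lb\in O$, put $d=d_\lb$, and let $L$ be the field of definition of $\lb$, of degree $f$. Then $W_L$ preserves $V_\lb$, and inertia acts on it by the scalar $\theta_\lb$.

\underline{The case $-\lb\notin\langle w\rangle\lb$:} Take $\lb,\dots,w^{f-1}\lb$ as representatives for $O/\pm1$. They are permuted by $w$, so $\sgn_O(w)=1$. We have $V_O=U\oplus U^\vee$ with $U=\Ind_{W_L}^{W_{F_v}}V_\lb$. Up to an unramified character, $\det U$ is the restriction of $\det V_\lb$ to $F_v^\times$. By (E2) and \eqref{thetalambda},
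\[
\eps(V_O)=\theta_\lb(-1)^d=\theta(z_O).
\]

\underline{The case $-\lb\in\langle w\rangle\lb$:} Now $f=2e$ and $w^e\lb=-\lb$. Take $\lb,\dots,w^{e-1}\lb$ as representatives. Exactly one of them is moved out of this set by $w$, so $\sgn_O(w)=(-1)^d$. We have $V_O=\Ind_{W_L}^{W_{F_v}}V_\lb$, so $\eps(V_O)=\eps(V_\lb)$ by (E1).

Let $L_0\subset L$ be the subfield of degree $e$ over $F_v$. Pairing the terms $j$ and $j+e$ in \eqref{thetalambda} gives
\begin{equation}\label{paired}
\theta_\lb(x)=\theta\Big(\prod_{j=0}^{e-1}(w^j\lb)\big(\sigma^j(x/\sigma^ex)\big)\Big).
\end{equation}
So $\theta_\lb$ is trivial on $\mc O_{L_0}^\times$, and it extends uniquely to a character $\chi$ of $L^\times/L_0^\times$. Write $V_\lb=\chi\otimes U$ with $U$ unramified of dimension $d$.

To find $\det U$, consider $t=s^e\in W_{L_0}$. It acts symplectically on $V_\lb\oplus V_{-\lb}$ and exchanges the two summands. Hence
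\[
1=\det(t\,|\,V_\lb\oplus V_{-\lb})=(-1)^d\det(t^2\,|\,V_\lb).
\]
The element $t^2\in W_L$ is the transfer of $t$. It therefore corresponds to an element of $L_0^\times$ of valuation $\pm1$, on which $\chi$ is trivial. This gives $(\det U)(\varpi)=(-1)^d$.

Choose a unit $y\in L$ with $\sigma^ey=-y$. By (E3), (E4) and \eqref{paired},
\[
\eps(V_\lb)=(-1)^{dn}\chi(y)^d=(-1)^{dn}\,\theta\Big(\prod_{j=0}^{e-1}(w^j\lb)(-1)\Big)^d=\sgn_O(w)^n\theta(z_O).\qedhere
\]
\end{proof}

\section{Regular Types}
Throughout this section $v\notin S_0$ and $q=q_v>q_0$. Since $F$ is fixed, the residue characteristic is then as large as we like. Write $k=k_v$ and $G_n=G(\mc O_v/\mf p_v^n)$.

A \emph{type of level $n$} will mean an irreducible representation $\tau$ of $G_n$, regarded as a representation of $K_v$. The types of level $n$ carry the Plancherel probability measure
\[
\mu_n(\tau)=(\dim\tau)^2/|G_n|.
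\]
We will use Steinberg's theorem \cite[14.16]{Ste68} that $G_k$ has exactly $q^{\dim G-\rank G}$ maximal tori defined over $k$.

\subsection{Definitions}\label{typedefs}
\subsubsection{Level one}
Let $T$ be a maximal torus of $G_k$, lifted to $\mc O_v$, and let $\theta$ be a character of $T(k)$ that is regular of level $1$. Then $\theta$ is in general position. By \cite[\S\S6--7]{DL76}, the Deligne--Lusztig character $\pm R_T^\theta$ is the character of a type $\tau$ with
\[
\dim\tau=\frac{|G_1|}{q^{(\dim G-\rank G)/2}\,|T(k)|}.
\]
Its central character is the restriction of $\theta$, and it determines $(T,\theta)$ up to $G_1$-conjugacy. We call these types \emph{regular} and write $\theta_\tau=\theta$.

\subsubsection{Higher level}
Let $n\geq2$. The kernel of $G_n\to G_{n-1}$ is $\mf g(k)$, and we identify its character group with $\mf g^*(k)$. Every type lies over a single $G_1$-orbit in $\mf g^*(k)$.

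For a maximal torus $T$ of $G_k$, regard $\mf t^*$ as the $T$-fixed subspace of $\mf g^*$. Call $Y\in\mf t^*(k)$ regular if $Y(d\lb(1))\neq0$ for all $\lb\in\Sigma$. An invariant form identifies such a $Y$ with a regular element of $\mf t$ that no nontrivial Weyl element fixes. So its stabilizer in $G_k$ is exactly $T$ \cite[\S3]{Ste75}. A type is \emph{regular} if it lies over a regular $Y$.

Fix one $Y$ in each regular orbit, and lift its torus $T$ to $\mc O_v$. The stabilizer of $Y$ in $G_n$ is the preimage of $T(k)$. By Clifford theory, a type $\tau$ over $Y$ is induced from a unique irreducible representation of this stabilizer lying over $Y$. Twisting that representation by a character $\chi$ of $T(k)$ gives a type $\tau\cdot\chi$ over $Y$ of the same dimension.

The construction of G\'erardin \cite{Ger75} and Adler \cite{Adl98} labels the types over $Y$ by characters $\theta_\tau$ of $T(\mc O_v/\mf p_v^n)$. We use only the following properties of this labelling:
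\begin{enumerate}
\item[(T1)] $\theta_\tau$ restricts to $Y$ on $\mf t(k)$.
\item[(T2)] $\theta_{\tau\cdot\chi}=\theta_\tau\chi$.
\item[(T3)] $\theta_\tau$ agrees with $\om_\tau$ on $Z_G(\mc O_v)$.
\end{enumerate}
The normalizations in the literature differ by quadratic characters of $T(k)$ that are trivial on the center, and any of them may be used. By (T1), $(\theta_\tau)_\lb$ is nontrivial on $1+\mf p_v^{n-1}\mc O_L$ exactly when $Y(d\lb(1))\neq0$. So $\theta_\tau$ is regular of level $n$.

\subsection{Parameters}\label{parameters}
At the finite places outside $S_0$, we use exactly two properties of the assignment $\pi_v\mapsto\varphi_{\pi_v}$:
\begin{enumerate}
\item[(L1)]
If $\pi_v$ has a $K_v$-fixed vector, then $\varphi_{\pi_v}$ is trivial on $I_{F_v}\times\SL_2$.
\item[(L2)]
If $q_v>q_0$ and $\pi_v$ contains a regular type $\tau$, then $\varphi_{\pi_v}|_{I_{F_v}}$ is $\wh G$-conjugate to $\hat\theta_\tau$.
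\end{enumerate}
All statements about root numbers in this paper refer to an arbitrary assignment with these properties.

Property (L1) is the Satake parametrization. Property (L2) is the standard definition of the parameter on inertia for these representations. A representation containing $\tau$ has supercuspidal support attached to $(T,\theta_\tau)$, on the Levi subgroup in which $T$ is elliptic \cite{MP96,KY17}. The parameters of such supercuspidals are built from $\hat\theta_\tau$ in \cite{DR09,Ree08,Kal19}. For $\PGL_2$ this is the classical correspondence \cite{BH06}. Comparisons with Fargues--Scholze parameters, which we do not need, are made in \cite{CF26,Fu26}.

For a regular type $\tau$ of level $n$ with torus $T$, define
\[
\eps(\tau)=\sgn_r(w_T)^n\theta_\tau(z_T).
\]
Put $\eps(\tau)=0$ if $\tau$ is not regular. By (L2) and proposition \ref{localformula},
\begin{equation}\label{typesign}
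\eps(r\circ\varphi_{\pi_v})=\eps(\tau)\quad\text{whenever $\tau$ is regular and }\pi_v[\tau]\neq0.
\end{equation}

\subsection{Plancherel Averages}

\begin{prop}\label{localaverage}
The following hold uniformly in $n\geq1$.
\begin{enumerate}
\item
The types of level $n$ that are not regular have $\mu_n$-measure $O(q^{-1})$.
\item
If $r$ is anomalous and $\gamma\in Z_G(\mc O_v)$, then $\sum_\tau\mu_n(\tau)\eps(\tau)\om_\tau(\gamma)^{-1}=O(q^{-1})$.
\item
If $r$ is anomaly-free, then $\eps(\tau)=\eta_r(\mf p_v)^n\om_\tau(z_r)$ for every regular $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (3) follows from corollary \ref{dichotomy}(1), since $\theta_\tau$ and $\om_\tau$ agree on the center. For part (2), corollary \ref{dichotomy}(2) shows that $z_T\gamma^{-1}$ has nontrivial image in $T(k)$. For regular $\tau$,
\begin{equation}\label{summand}
\eps(\tau)\om_\tau(\gamma)^{-1}=\sgn_r(w_T)^n\theta_\tau(z_T\gamma^{-1}).
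\end{equation}

\underline{Level one:} A regular type arises from exactly $|G_1|/|T(k)|$ pairs $(T,\theta)$. By the dimension formula, for any function $c$ on types,
\[
\sum_{\tau\text{ regular}}\mu_1(\tau)c(\tau)=\frac1{q^{\dim G-\rank G}}\sum_T\frac1{|T(k)|}\sum_{\theta\text{ regular}}c(\pm R_T^\theta).
\]
By Steinberg's count, the outer sum is an average over the tori $T$.

We claim that for each $T$, a proportion $O(q^{-1})$ of the characters $\theta$ are not regular. Let $\lb\in\Sigma$ have field of definition $L$ of degree $f$. The character $\theta_\lb$ is trivial exactly when $\theta$ kills the image of $N_{L/F_v}\circ\lb:k_L^\times\to T(k)$. Choose $\nu$ in a fixed basis of the dual of $X$ with $\langle\lb,\nu\rangle\neq0$. Composing with $\nu$ gives the map $x\mapsto x^l$, where
\[
l=\sum_{j=0}^{f-1}\langle w_T^j\lb,\nu\rangle q^j.
\]
The coefficients are bounded and not all zero, so $0<|l|\ll q^{f-1}$ for $q>q_0$. The image of $N_{L/F_v}\circ\lb$ therefore has at least $(q^f-1)/|l|\gg q$ elements. This proves the claim, and with it part (1).

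The sum of $\theta(z_T\gamma^{-1})$ over all characters $\theta$ of $T(k)$ is zero. So part (2) follows from the claim and \eqref{summand}.

\underline{Higher level:} The regular representation of $G_n$ restricts to a multiple of the regular representation of $\mf g(k)$. The measure of the regular types is therefore the proportion of regular elements in $\mf g^*(k)$. For each $T$ and each $\lb\in\Sigma$, the equation $Y(d\lb(1))=0$ defines a proper $k$-subspace of $\mf t^*(k)$, because $d\lb(1)\neq0$ for $q>q_0$. A regular element determines its torus. So the number of regular elements is at least
\[
q^{\dim G-\rank G}\cdot q^{\rank G}\,(1-|\Sigma|/q).
\]
This proves part (1).

For part (2), fix a regular $Y$ and a character $\chi$ of $T(k)$ with $\chi(z_T\gamma^{-1})\neq1$. The map $\tau\mapsto\tau\cdot\chi$ permutes the types over $Y$ and preserves $\mu_n$. By (T2), it multiplies \eqref{summand} by $\chi(z_T\gamma^{-1})$. So the sum over these types is zero.
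\end{proof}

\begin{note}
The order of the local error is sharp. Take $G=\PGL_2$ and $r=\Sym^3$. The Steinberg representation and its unramified quadratic twist have opposite root numbers. At level $\mf p_v$, each carries a share $1/(2q+2)$ of the Plancherel measure weighted by the dimension of the fixed vectors.
\end{note}

\section{Geometric Side Details}

\subsection{Test Functions}
Let $\mf n=\prod_v\mf p_v^{n_v}$, and assume that $q_v>q_0$ for all $v|\mf n$. For each such $v$, let $c_v$ be a function on the types of level $n_v$ with $|c_v|\leq1$. Define a function supported on $K_v$ by
\[
h_v(g)=\sum_\tau c_v(\tau)(\dim\tau)\overline{\tr\tau(g)}.
\]
Then
\begin{equation}\label{spectral}
\tr\pi_v(h_v)=\sum_\tau c_v(\tau)\dim\pi_v[\tau].
\end{equation}
For central $\gamma\in K_v$ we have $h_v(\gamma)=|G_{n_v}|\,E_v(c_v,\gamma)$, where
\[
E_v(c_v,\gamma)=\sum_\tau\mu_{n_v}(\tau)c_v(\tau)\om_\tau(\gamma)^{-1}.
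\]

\begin{lem}\label{pointwise}
There is a constant $C$, independent of $v$, $n_v$ and $c_v$, with the following properties.
\begin{enumerate}
\item
$|h_v(g)|\leq Cq_v^{-1}|G_{n_v}|$ if the image of $g$ in $G(k_v)$ is not central.
\item
$|(h_v)_M|\leq Cq_v^{-1}|G_{n_v}|\cdot(\1_{K_v})_M$ for every proper Levi subgroup $M$ in \eqref{arthur}.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathrm{cl}(g)$ be the conjugacy class of $g$ in $G_{n_v}$. By Cauchy--Schwarz and the orthogonality relations,
\[
|h_v(g)|\leq\Big(\sum_\tau(\dim\tau)^2\Big)^{1/2}\Big(\sum_\tau|\tr\tau(g)|^2\Big)^{1/2}=\frac{|G_{n_v}|}{|\mathrm{cl}(g)|^{1/2}}.
\]
The class $\mathrm{cl}(g)$ surjects onto a conjugacy class of $G(k_v)$. The centralizer of a noncentral element of a connected reductive group has codimension at least $2$. It is cut out by equations of bounded degree, so it has $O(q_v^{\dim G-2})$ points over $k_v$. Thus $|\mathrm{cl}(g)|\gg q_v^2$, which proves (1).

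For (2), enlarge $q_0$ so that the chosen parabolic $P=MN$ and its Levi decomposition extend over $\mc O_v$. Since $h_v$ is a class function on $K_v$, its constant term is supported on $M(\mc O_v)$. There it is given by
\[
(h_v)_M(x)=\int_{N(\mc O_v)}h_v(xu)\,du,\qquad\vol N(\mc O_v)=1.
\]
For a given $x$, at most one $u\in N(k_v)$ makes $xu$ central in $G(k_v)$, and $|N(k_v)|\geq q_v$. Use the bound $|h_v|\leq|G_{n_v}|$ on this coset and part (1) elsewhere. Since $(\1_{K_v})_M=\1_{M(\mc O_v)}$, this proves (2).
\end{proof}

\subsection{Main Term and Error Term}
Let $h$ be the product of $f_0$, the functions $h_v$ for $v|\mf n$, and $\1_{K_v}$ at the other finite places. Put
\[
Z_0=Z_G(F)\cap(\operatorname{supp}f_0\cdot K^{S_0}),\qquad D=b\,(\dim\xi)\,[U(1):U(\mf n)].
\]
The set $Z_0$ is finite because the center of $G_\infty$ is compact.

\begin{prop}\label{geometric}
If $q_0$ is large enough, then for all regular $\xi$,
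\[
\frac{\Tr_\xi(h)}D=\sum_{\gamma\in Z_0}u_\xi(\gamma)f_0(\gamma)\prod_{v|\mf n}E_v(c_v,\gamma)+O\Big(\prod_{v|\mf n}\frac C{q_v}\Big).
\]
\end{prop}

\begin{proof}
Let $h^0=|f_0|\otimes\1_{K^{S_0}}$. The support of $h$ lies in that of $h^0$. So only a fixed finite set of pairs $(M,\gamma)$ contributes to \eqref{arthur}. Since $[U(1):U(\mf n)]=\prod_{v|\mf n}|G_{n_v}|$, the central terms give the displayed sum.

Suppose that $M=G$ and $\gamma$ is not central. Then $\Ad\gamma$ is semisimple and nontrivial, so its characteristic polynomial is not a power of $x-1$. For $q_v>q_0$ this remains true modulo $\mf p_v$. Hence no conjugate of $\gamma$ in $K_v$ has central image in $G(k_v)$, and lemma \ref{pointwise}(1) applies on the whole orbit. If $M\neq G$, lemma \ref{pointwise}(2) applies. In both cases
\[
|O^M_\gamma(h_M)|\leq[U(1):U(\mf n)]\cdot\prod_{v|\mf n}\frac C{q_v}\cdot O^M_\gamma(h^0_M).
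\]
The last factor is independent of $\mf n$, and $|\Phi_M(\gamma,\xi)|\ll\dim\xi$.
\end{proof}

\section{Final Computation}

\subsection{Proof of the Main Theorem}\label{final}
The last sentence of theorem \ref{main} is corollary \ref{dichotomy}(2). If some $v|\mf n$ has $q_v\leq q_0$, then $\delta(\mf n)\geq q_0^{-1}$ and the two estimates are trivial. So assume that $q_v>q_0\geq C$ for all $v|\mf n$.

Refine $\mc F$ to a family of pairs $(\pi,\tau)$. Here $\tau=(\tau_v)_{v|\mf n}$ is a tuple of types of levels $n_v$, and the weight of the pair is
\[
a(\pi,\tau)=m_\disc(\pi)\dim\big((\pi^\infty)^{U(\mf n)}[\tau]\big).
\]
Then $\sum_\tau a(\pi,\tau)=a(\pi)$. Call a pair \emph{good} if every $\tau_v$ is regular. By \eqref{spectral},
\begin{equation}\label{pairs}
\Tr_\xi(h)=\sum_{(\pi,\tau)}a(\pi,\tau)\bar f_0(\pi)\prod_{v|\mf n}c_v(\tau_v).
\end{equation}
We apply proposition \ref{geometric} three times.

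\underline{The size of the family:} Take $f_0=\vol(U_0)^{-1}\1_{U_0}$, so that $\bar f_0=1$, and take all $c_v=1$. The number $E_v(1,\gamma)$ is $1$ if $\gamma\equiv1\pmod{\mf p_v^{n_v}}$ and $0$ otherwise. Since $\mf n\neq(1)$ and $q_0$ is large, only $\gamma=1$ contributes and the error is less than half the main term. Hence $|\mc F|\asymp D$.

\underline{The pairs that are not good:} Keep the same $f_0$. At one place $v|\mf n$, let $c_v$ be the indicator function of the types that are not regular, and take the constant function $1$ at the others. By proposition \ref{localaverage}(1), $\Tr_\xi(h)\ll D/q_v$. Summing over $v$ shows that the pairs that are not good have total weight $O(\delta(\mf n)|\mc F|)$.

\underline{The anomalous case:} Now let $f_0$ be arbitrary and take $c_v(\tau)=\eps(\tau)$ at every $v|\mf n$. By proposition \ref{localaverage}(2), $\Tr_\xi(h)\ll\delta(\mf n)D$. For a good pair of positive weight, (L1) and \eqref{typesign} give
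\[
\eps^{S_0}(\pi,r)=\eps_\infty\prod_{v|\mf n}\eps(\tau_v),
\]
where the archimedean factor $\eps_\infty$ depends only on $\xi$. By \eqref{pairs}, the good pairs contribute $\eps_\infty\Tr_\xi(h)$ to the sum in part (1). Since $\pi$ is unitary, $|\bar f_0(\pi)|\leq\|f_0\|_1$, so the other pairs contribute $O(\delta(\mf n)|\mc F|)$. This proves part (1).

\underline{The anomaly-free case:} Since $z_r\in Z_G(F)$, we have $\prod_v\om_{\pi_v}(z_r)=1$. Hence
\[
\eps(\pi,r)=\prod_v\eps^\natural(\pi_v,r).
\]
Let $(\pi,\tau)$ be a good pair of positive weight. The element $z_r$ is central of finite order, so it lies in every maximal compact subgroup $K_v$. By (L1), the factor at a finite place $v\notin S_0$ prime to $\mf n$ is therefore $1$. At $v|\mf n$, the factor is $\eta_r(\mf p_v)^{n_v}$ by \eqref{typesign} and proposition \ref{localaverage}(3). So $\pi$ satisfies \eqref{sign}. A representation that violates \eqref{sign} thus has all of its weight on pairs that are not good. This proves part (2). \qed

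\subsection{A Single Discrete Series}\label{single}
Let $\mc F(\pi_0,\mf n)$ be the subfamily with $\pi_\infty=\pi_0$.

\begin{cor}\label{weightaspect}
Fix $\mf n$ and $f_0$. If $\xi$ is regular and $m(\xi)$ is large enough, then theorem \ref{main} holds for $\mc F(\pi_0,\mf n)$ for every $\pi_0\in\Pi(\xi)$. The implied constants are independent of $\mf n$.
\end{cor}

\begin{proof}
The proof above uses finitely many test functions $h$, none of which depends on $\xi$. By \eqref{dalal}, replacing $\Tr_\xi$ by $|\Pi(\xi)|\Tr_{\pi_0}$ changes each trace by $O_{\mf n}(D/m(\xi))$. For large $m(\xi)$, all three estimates are unaffected.
\end{proof}

In the anomaly-free case, the exceptions can be bounded for every discrete series, with no regularity condition.

\begin{prop}\label{allweights}
Let $r$ be anomaly-free, let $\xi$ be any dominant weight, and let $\pi_0\in\Pi(\xi)$. The sum of $m_\cusp(\pi)\dim(\pi^\infty)^{U(\mf n)}$ over the cuspidal $\pi$ with $\pi_\infty=\pi_0$ that violate \eqref{sign} is
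\[
O\big(\delta(\mf n)\,(\dim\xi)\,[U(1):U(\mf n)]\big).
\]
\end{prop}

\begin{proof}
Put $Q=U(1)/U(\mf n)$. The $Q$-module $\bigoplus_{\pi_\infty=\pi_0}m_\cusp(\pi)(\pi^\infty)^{U(\mf n)}$ embeds in the middle degree cuspidal cohomology of level $U(\mf n)$ with coefficients in $\xi^\vee$. By \cite{Bor81}, cuspidal cohomology embeds in ordinary cohomology, which by Shapiro's lemma is
\[
\bigoplus_iH^{\bullet}\big(\Gamma_i,\ \xi^\vee\otimes\C[Q]\big).
\]
Here the $\Gamma_i$ are finitely many arithmetic groups that do not depend on $\mf n$. Each has a resolution by finitely generated free modules \cite{BS73}. So our module is a subquotient of $O(\dim\xi)$ copies of $\C[Q]$.

This proves the bound if some $v|\mf n$ has $q_v\leq q_0$. Otherwise, by proposition \ref{localaverage}(1), the tuples $\tau$ with a non-regular component occupy a proportion $O(\delta(\mf n))$ of $\C[Q]$. As in section \ref{final}, a representation that violates \eqref{sign} contains only such tuples.
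\end{proof}

\section{Corollaries}\label{corollaries}
In this section $G$ is split and adjoint, $E=F$ and $S_0=\emptyset$. If $r$ is anomaly-free, then $z_r=1$ and $\eta_r=1$, and \eqref{sign} says that $\eps(\pi,r)$ equals its archimedean factor $\eps_\infty(\xi)$.

\subsection{Symmetry Types}

\begin{cor}\label{proportions}
Consider any sequence of families $\mc F(\xi,\mf n)$ with $\xi$ regular, $\mf n\neq(1)$ and $\delta(\mf n)\to0$. The proportion of members with $\eps(\pi,r)=-1$ is
\[
\begin{cases}
\frac12+o(1)&\text{if $r$ is anomalous},\\[2pt]
\frac12(1-\eps_\infty(\xi))+o(1)&\text{if $r$ is anomaly-free}.
\end{cases}
\]
\end{cor}

For irreducible $r$, the universality conjecture of \cite{SST16} therefore predicts the type $\mathrm O$ in the first case. In the second it predicts $\SO(\mathrm{even})$ or $\SO(\mathrm{odd})$, according to the weight. Both can occur for the same $r$.

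\begin{cor}\label{bothsigns}
Let $r$ be minuscule and anomaly-free. Then for each sign there is a nonempty open cone in the dominant chamber such that $\eps_\infty(\xi)$ has that sign whenever $\xi+\rho$ lies in the cone.
\end{cor}

\begin{proof}
It suffices to vary the weight at one real place. The weights of $r$ have multiplicity one, and the only weights proportional to $\lb$ are $\pm\lb$. Since $r$ is irreducible and symplectic, every $\langle\lb,2\rho\rangle$ is odd. Crossing the hyperplane $\lb^\perp$ at a generic point changes $\zeta^+$ by $\pm2\lb$. By proposition \ref{archformula}, this changes the sign.

It remains to find a weight that takes both signs on the dominant chamber. Suppose there is none. Then every weight is a nonnegative or a nonpositive combination of simple roots. Walk from the highest weight to the lowest by subtracting simple roots. At some step $\lb\geq0\geq\lb-\alpha$, so $\lb$ is a multiple of $\alpha$. Since $\langle\lb,\alpha^\vee\rangle=1$, we get $\lb=\alpha/2$. The proof of lemma \ref{parity} then gives $\sgn_r(s_\alpha)=-1$, which is a contradiction.
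\end{proof}

By corollary \ref{dichotomy}, this applies to the $56$-dimensional representation for $E_7$. It also applies to the spin representation for $\PGSp_{2n}$ when $n\equiv1,2\pmod4$ and $n\geq5$. By contrast, the standard representation of $\wh G=\Sp_{2n}$ has $I_\alpha=1$ at the long roots. So the signs equidistribute for $\SO_{2n+1}$, and in particular for the spinor $L$-functions of $\PGSp_4=\SO_5$.

\subsection{Families with Forced Central Zeros}
Now take $F=\Q$.

\begin{cor}
Let $a$ be odd. Consider the family on $\PGL_2$ of even weight $k\geq4$ and principal level $N>1$.
\begin{enumerate}
\item
If $a\equiv1\pmod4$, each value of $\eps(\pi,\Sym^a)$ has proportion $\frac12+O(\delta(N))$.
\item
If $a\equiv7\pmod8$, then $\eps(\pi,\Sym^a)=1$ for a proportion $1-O(\delta(N))$.
\item
If $a\equiv3\pmod8$, then $\eps(\pi,\Sym^a)=-1$ and $L(\frac12,\pi,\Sym^a)=0$ for a proportion $1-O(\delta(N))$.
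\end{enumerate}
\end{cor}

\begin{proof}
Write $a=2j-1$. The Dynkin index is $1^2+3^2+\dots+a^2\equiv j\pmod2$. If $j$ is even, \eqref{realeps} gives
\[
\eps_\infty=\prod_{l=1}^ji^{(2l-1)(k-1)+1}=i^{j^2(k-1)+j}=(-1)^{j/2}.
\]
The function $L(s,\pi,\Sym^a)$ is holomorphic at $\frac12$ and satisfies a functional equation with sign $\eps(\pi,\Sym^a)$. This is \cite{NT21} for forms without complex multiplication and is classical for the rest.
\end{proof}

\begin{cor}
Fix an even $k\geq10$. Among the cuspidal representations of $\PGSp_{10}$ that are holomorphic of scalar weight $k$ and have principal level $p$, a proportion $1-O(1/p)$ have spinor root number $-1$.
\end{cor}

\begin{proof}
The infinitesimal character is $\mu=(k-1,\dots,k-5)$, and the weights of the spin representation are $\frac12(\pm1,\dots,\pm1)$. For $k\geq10$, a weight pairs positively with $\mu$ exactly when it has at least three plus signs. Among these $16$ weights, each coordinate is positive $11$ times and negative $5$ times. So $\zeta^+=(3,\dots,3)$, and
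\[
\eps_\infty=i^{16+2\langle\zeta^+,\mu\rangle}=i^{16+6(5k-15)}=-1.
\]
The family has size $\gg p^{\dim G}$ by the dimension formula of \cite{Wak18}. Now apply proposition \ref{allweights}.
\end{proof}

\end{document}
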